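\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\epsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\Op}{\mathfrak{Op}^{\epsilon}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Oh}{\mathcal O}

\begin{document}

\begin{center}
\textbf{\large Peierls' substitution for a disordered band:\\ Landau gaps, the Dingle factor and Hall plateaus}
\end{center}
\begin{center}
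Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study a $2d$ tight-binding band in a weak magnetic field $\e$, introduced through Peierls' substitution, with a random potential of size $\sqrt\e$. This potential is much larger than the Landau level spacing, which is of order $\e$. We prove that near any regular energy with a non-flat Fermi curve, the density of states is given on the scale $\e$ by the self-consistent Born approximation. The gaps of order $\e$ of this approximation are mobility gaps of the random operator, and they carry the Hall conductance of the clean crystal.

For a single closed Fermi curve we derive the Dingle factor of the de Haas--van Alphen effect and a sharp threshold, in terms of the cyclotron frequency $\omega_c$ and the lifetime $\tau$. If $\omega_c\tau>\pi/2$, every Landau gap survives as a Hall plateau on which the states are localized essentially within a cyclotron radius. If $\omega_c\tau<\pi/2$, the gaps are filled and the states spread much further.
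\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background of the problem and the plan of the paper}

Peierls' substitution \cite{Pe} describes a Bloch band $\lambda(\theta)$ in a weak magnetic field $\e$ by the operator $\lambda(\theta-A(x))$. Its main prediction is Onsager's ladder of Landau levels \cite{On}, separated by gaps of order $\e$. For a perfect crystal in a constant field, the substitution and the ladder were put on a rigorous basis by Nenciu and by Helffer and Sj\"ostrand \cite{Ne,HS1,HS2}. One then wants to know how much irregularity the gaps can bear. Cornean, Helffer and Purice \cite{CHP1,CHP2} showed that the lowest gaps survive a small, slowly varying modulation of the field, and they have since extended the substitution to more general fields \cite{CHP3}.

In these gap theorems the perturbation is small on the scale of the gap. In a real sample the impurity potential has a size $g\gg\e$, and yet Landau quantization is observed at the Fermi level. The physical criterion compares the level spacing $\omega_c\sim\e$ with the scattering rate $1/\tau\sim g^2$, so the critical size should be $g\sim\sqrt\e$. Dingle \cite{Di} predicted that the magnetic oscillations are damped by the factor $e^{-\pi/\omega_c\tau}$. The self-consistent Born approximation of Ando and Uemura \cite{AU} predicts the whole density of states, with gaps closing at $\omega_c\tau=\pi/2$; see \cite{VA,DMPZ}. Diagrammatic arguments indicate that it becomes exact for high Landau levels \cite{BC}.

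The Hall conductance is known to be an integer in a mobility gap \cite{Ku,BES,AG}. Mobility gaps, and delocalized energies between them, have been obtained for Landau Hamiltonians \cite{CH,Wa,GKS} and for lattice Chern insulators \cite{PRR}. As far as we know, the existing constructions of non-trivial plateaus need the potential to be typically at most of the order of the clean gap, which here means $g=\Oh(\e)$. We also know of no derivation of the Dingle factor from the Hamiltonian for a potential of finite variance.

The present paper treats the critical size $g\sim\sqrt\e$. Theorem \ref{main} justifies the self-consistent Born approximation and shows that its gaps are mobility gaps. Corollary \ref{C1} gives the Dingle factor and the damping of all higher harmonics. Corollary \ref{C2} gives the threshold $\pi/2$. It also shows that a field of order $g^2$ is enough to create of the order of $g^{-2}$ Hall plateaus and delocalized energies in a weakly disordered Anderson model.

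Our use of matrix concentration, $\ell^p$ bounds and self-consistent equations in Sections \ref{S4} and \ref{S7} follows the work of Black, Drogin and Hern\'andez \cite{BDH} on quantum diffusion without a magnetic field. The flow in Section \ref{S5} is inspired by the method of characteristics for Dyson's Brownian motion, as in \cite{AH}.

Two limitations should be stated. We work with the Peierls Hamiltonian of a single band of finite range, not with the continuum operator. Also, for $\omega_c\tau<\pi/2$ we do not exclude localization, or plateaus, on length scales much larger than the cyclotron radius.

The plan is the following:
\begin{itemize}
\item The remainder of this section describes the model, and Section \ref{S2} contains the results.
\item Section \ref{S3} collects the deterministic estimates.
\item Section \ref{S4} identifies the density of states, and Section \ref{S5} shows that it is almost zero in the gaps.
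\item Section \ref{S6} treats localization and the Hall conductance, while Section \ref{S7} treats the interior of the bands.
\item Section \ref{S8} solves the self-consistent equation for a closed Fermi curve and proves the corollaries.
\end{itemize}

\subsection{Notation and conventions}

We work in $\ell^2(\Z^2)$, with canonical basis $(e_\alpha)$, norm $\|\cdot\|$ and position operators $X_1,X_2$. We write $T(\alpha,\beta)=\langle e_\alpha,Te_\beta\rangle$, $\alpha\wedge\beta=\alpha_1\beta_2-\alpha_2\beta_1$, $|\alpha|=\max_j|\alpha_j|$, $\langle x\rangle=1+|x|$ and $\Lambda_L=\{|\alpha|\le L\}$. The open upper half-plane is $\C_+$, and $\ell:=\log(1/\e)$.

The parameter $\e$ is always small, and the positive constants $c,C$ do not depend on it. An event is \emph{overwhelming} if its probability is at least $1-C\exp(-\e^{-c})$.

\subsection{The Hamiltonian}

The Peierls quantization of a trigonometric polynomial $F(\theta)=\sum_\gamma \hat F(\gamma)e^{-i\theta\cdot\gamma}$ on $\mathbb T_*=(\R/2\pi\Z)^2$ is the magnetic matrix
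$$\Op(F)(\alpha,\beta):=e^{i\e\,\alpha\wedge\beta/2}\,\hat F(\alpha-\beta).$$
Since $\alpha\wedge\gamma+\gamma\wedge\beta-\alpha\wedge\beta=(\alpha-\gamma)\wedge(\gamma-\beta)$, we have in operator norm
\begin{equation}\label{prod}
\Op(F_1)\Op(F_2)=\Op(F_1F_2)+\Oh(\e).
\end{equation}
We fix a real trigonometric polynomial $\lambda$ with $\supp\hat\lambda\subset\Lambda_{r_0}$ and put $H^\e:=\Op(\lambda)$.

\begin{hypothesis}\label{H1}
The potential $V$ is the multiplication by $v_\alpha=\mathfrak v(\xi_\alpha)$, where the $\xi_\alpha$ are independent standard Gaussian variables and $\mathfrak v$ is a real Lipschitz function. The law of $v_\alpha$ has mean $0$, variance $1$ and a bounded density.
\end{hypothesis}

Both the Gaussian and the uniform law are allowed. Our operator is
\begin{equation}
H^{\e,\kappa}:=H^\e+gV,\qquad g:=\sqrt{\kappa\e},\qquad G(z):=(H^{\e,\kappa}-z)^{-1}.
\end{equation}
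An additional non-constant field with smooth vector potential $A$ is introduced by multiplying the matrix elements by $\exp(-i\int_{[\alpha,\beta]}A)$. The resulting operator is denoted by $H_A^{\e,\kappa}$.

The magnetic translations $\psi\mapsto e^{i\e X\wedge\gamma/2}\psi(\cdot-\gamma)$ commute with $H^\e$ and preserve the law of $V$. We call this property \emph{covariance}.

\subsection{The density of states and the Hall conductance}

The density of states $\nu_\kappa$ is the expectation of the spectral measure of $H^{\e,\kappa}$ in $e_0$. For $\kappa>0$ it has no atoms, by Wegner's estimate. We put $m_0(w):=\int(x-w)^{-1}d\nu_0(x)$; the dependence on $\e$ is left implicit. We use the following known facts.
\begin{enumerate}
\item For $z\in\C_+$ the \emph{self-consistent Born equation}
\begin{equation}\label{scba}
\m_\kappa(z)=m_0\big(z+\kappa\e\,\m_\kappa(z)\big)
\end{equation}
has exactly one solution $\m_\kappa(z)\in\C_+$ \cite{Pa}. It is the Stieltjes transform of the free convolution of $\nu_0$ with a semicircle law. Set
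$$\Phi_\kappa(w):=w-\kappa\e\,m_0(w).$$
By uniqueness,
\begin{equation}\label{uniq}
\m_\kappa(\Phi_\kappa(w))=m_0(w)\quad\text{whenever } w\in\C_+\text{ and }\Phi_\kappa(w)\in\C_+.
\end{equation}
The gaps of the free convolution consist of the points $\Phi_\kappa(w)$ with $w\in\R\setminus\sigma(H^\e)$ and $\Phi_\kappa'(w)>0$ \cite{Bi1}.
\item The Hall conductance of the Fermi projection $P=P^\kappa_E:=1_{(-\infty,E]}(H^{\e,\kappa})$ is
$$\Ch(P):=2\pi i\sum_{\alpha,\beta}(\alpha\wedge\beta)\,\E\big[P(0,\alpha)P(\alpha,\beta)P(\beta,0)\big].$$
It is an integer if $\sum_\alpha|\alpha|^2\E|P(0,\alpha)|^2<\infty$ \cite{BES}.
\item As long as $w$ stays in a gap of $H^\e$, the integer $\Ch(P^0_w)$ is constant and $\e\mapsto\nu_0((-\infty,w])$ is affine with slope $\pm\Ch(P^0_w)/2\pi$, the sign being fixed by the orientation (St\v reda's formula, see \cite{Be}).
\end{enumerate}

\section{The main results}\label{S2}

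\subsection{The limiting profile}\label{profile}

For $\Delta>0$ let $\Psi_\Delta(\varphi):=\varphi+\frac\Delta2\cot\frac\varphi2$. The following facts are Biane's description of the free unitary Brownian motion at time $\Delta$ \cite{Bi2}, written in the angle variable.

For $\Theta\in\C_+$ the equation $\Psi_\Delta(\varphi)=\Theta$ has a unique solution $\varphi_\Delta(\Theta)\in\C_+$, and $\varphi_\Delta$ extends continuously to $\R$. On $\R$, the function $D_\Delta:=\frac2\Delta\im\varphi_\Delta$ has the Poisson extension $-\im\cot(\varphi_\Delta/2)$ and the Fourier series
\begin{equation}
D_\Delta(\Theta)=1+2\sum_{k\ge1}R_k(\Delta)\cos k\Theta,\qquad
R_k(\Delta)=\frac{e^{-k\Delta/2}}{k}\sum_{j=0}^{k-1}\binom{k}{j+1}\frac{(-k\Delta)^j}{j!}.
\end{equation}
If $\Delta>4$, then $D_\Delta>0$ everywhere. If $\Delta\le4$, then $D_\Delta(\Theta)>0$ exactly when
$$\operatorname{dist}(\Theta,2\pi\Z)<\Theta_\Delta:=2\arcsin(\sqrt\Delta/2)+\tfrac12\sqrt{\Delta(4-\Delta)}.$$

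\subsection{Main statements}

\begin{hypothesis}\label{H2}
$J$ is a compact interval in the range of $\lambda$ which contains no critical value. For $E\in J$ the Fermi curve $\{\lambda=E\}$ contains no straight segment.
\end{hypothesis}

The Fermi curve may have several components, open or closed.

\begin{theorem}\label{main}
Assume Hypotheses \ref{H1} and \ref{H2}. There is $a>0$, depending only on $\lambda$ and $J$, with the following property. For all $b,\vartheta\in(0,1)$ there are $c,C,\e_0>0$ such that, for $0<\e\le\e_0$ and $b\le\kappa\le1/b$:
\begin{enumerate}
\item[\rm(i)] With probability at least $1-\exp(-\e^{-c})$,
$$|G(z)(0,0)-\m_\kappa(z)|\le\e^a\quad\text{for all $z$ with }\re z\in J,\ \ \e^{1+a}\le\im z\le\e^{1-a}.$$
The same bound holds for $\E\,G(z)(0,0)$.
\item[\rm(ii)] Let $E=\Phi_\kappa(w_0)$, where
\begin{equation}\label{gap}
w_0\in J,\qquad \operatorname{dist}(w_0,\sigma(H^\e))\ge b\e,\qquad \Phi_\kappa'(w_0)\ge b.
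\end{equation}
Then
\begin{equation}\label{dos}
\nu_\kappa([E-c\e,E+c\e])\le\exp(-\e^{-c})\qquad\text{and}\qquad \Ch(P_E^\kappa)=\Ch(P^0_{w_0}).
\end{equation}
Moreover, if $\|\operatorname{curl}A\|_\infty\le c\e^2$, $|\re z-E|\le c\e$ and $0<|\im z|\le1$, then
\begin{equation}\label{loc}
\E\,\big|(H_A^{\e,\kappa}-z)^{-1}(\alpha,\beta)\big|^{1/8}\le Cg^{-1/8}\exp\big(-\e^{1+\vartheta}|\alpha-\beta|\big).
\end{equation}
\item[\rm(iii)] Let $z=E+i\e^{1+a}$ with $E\in J$ and $\im\m_\kappa(z)\ge b$. Then
\begin{equation}\label{spread}
\sum_{|\alpha|>\e^{-1-a/3}}\E|G(z)(0,\alpha)|^2\ \ge\ \frac13\sum_\alpha\E|G(z)(0,\alpha)|^2 .
\end{equation}
\end{enumerate}
\end{theorem}

By the Simon--Wolff criterion, \eqref{loc} implies that the spectrum in $(E-c\e,E+c\e)$ is almost surely pure point \cite{AM}. The cyclotron radius is of order $\e^{-1}$. For $\vartheta<a/3$ the bounds \eqref{loc} and \eqref{spread} are incompatible, so the gaps and the bands have different localization lengths.

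\begin{hypothesis}\label{H3}
In addition to Hypothesis \ref{H2}, for $E\in J$ the Fermi curve is connected and contractible in $\mathbb T_*$.
\end{hypothesis}

For the Hofstadter model $\lambda=2\cos\theta_1+2\cos\theta_2$, any compact interval in $(-4,0)\cup(0,4)$ is allowed.

Let $\rho$ be the density of states of $H^0$ and $r(E):=\mathrm{p.v.}\int\rho(x)(x-E)^{-1}dx$. Let $S(E)$ be the area enclosed by the Fermi curve, with the sign chosen so that $S'=4\pi^2\rho$. We define
\begin{equation}
\omega_c:=\frac{\e}{2\pi\rho},\qquad \frac1\tau:=2\pi\rho g^2,\qquad
\Delta:=\frac{2\pi}{\omega_c\tau}=8\pi^3\kappa\rho^2,\qquad
\Theta:=\frac{S}{\e}-\pi+4\pi^2\kappa\rho\, r,
\end{equation}
all of them functions of $E$.

\begin{corollary}\label{C1}
Assume Hypotheses \ref{H1} and \ref{H3}. Let $f$ be continuous, with $x^2f(x)\to0$ at infinity. Then, as $\e\to0$, uniformly for $E\in J$ and $b\le\kappa\le1/b$,
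$$\frac1\e\int f\Big(\frac{x-E}\e\Big)d\nu_\kappa(x)=\rho\int f(x)\,D_\Delta(\Theta+4\pi^2\rho x)\,dx+o(1).$$
In particular, if the temperature $T$ is a fixed multiple of $\e$,
\begin{equation}\label{LK}
\frac{\partial}{\partial E}\int\frac{d\nu_\kappa(x)}{1+e^{(x-E)/T}}
=\rho\Big(1+2\sum_{k\ge1}R_k(\Delta)\,\frac{2\pi^2kT/\omega_c}{\sinh(2\pi^2kT/\omega_c)}\cos k\Theta\Big)+o(1).
\end{equation}
\end{corollary}

This is the Lifshitz--Kosevich formula with disorder, and $R_1=e^{-\pi/\omega_c\tau}$ is Dingle's factor.

\begin{corollary}\label{C2}
Assume Hypotheses \ref{H1} and \ref{H3}. Let $b\le\kappa\le1/b$ and let $\e$ be small. Then $J\subset\sigma(H^{\e,\kappa})$ almost surely, and:
\begin{enumerate}
\item[\rm(i)] The bound on $\nu_\kappa$ in \eqref{dos} and the estimate \eqref{loc} hold at every point of
$$I_n:=\big\{E\in J:\ \omega_c\tau>\pi/2,\ \ \Theta_\Delta+b\le\Theta-2\pi n\le2\pi-\Theta_\Delta-b\big\},\qquad n\in\Z.$$
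On $I_n$ the Hall conductance equals a constant integer $c_n$. If $E'\in I_n$ and $E''\in I_{n+1}$, then $|c_{n+1}-c_n|=1$ and localization fails in between:
\begin{equation}\label{deloc}
\sup_{E'\le E\le E''}\ \sup_\alpha\ \langle\alpha\rangle^{20}\,\E|P^\kappa_E(0,\alpha)|=\infty .
\end{equation}
\item[\rm(ii)] The bound \eqref{spread} holds at every $E\in J$ with $D_\Delta(\Theta)\ge b$. If $\kappa$ is fixed and $\omega_c\tau<\pi/2$ on $J$, this covers all of $J$ when $b$ is small.
\end{enumerate}
\end{corollary}

A constant additional field of order $\e^2$ shifts $\Theta$ by a full period. The order $\e^2$ allowed for $\operatorname{curl}A$ in \eqref{loc} is therefore optimal.

\subsection{An outline of the proof}

\begin{enumerate}
\item States of $H^\e$ in an energy window of width $\delta\ge\e$ satisfy an $\ell^4$ bound which gains a power of $\delta$ over interpolation between $\ell^2$ and $\ell^\infty$.
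\item In a box of polynomial size, $gV$ is with overwhelming probability small relative to $|H^\e-E|+\e^{1-a}$, although its norm is much larger than $\e$. The resolvent thus inherits the $\ell^4$ bound. This makes $G(0,0)$ almost deterministic and leads to \eqref{scba}.
\item The resulting error $\e^a$ is far too large to give localization. We switch on the disorder gradually and transport a test function along $s\mapsto\Phi_s$. The flow of spectral mass into a gap is then bounded by a small multiple of the mass in a slightly larger interval. Iterating gives the bound $\exp(-\e^{-c})$.
\item This bound starts a fractional moment argument all along the flow, so the Hall conductance cannot jump.
\item For a closed Fermi curve, Onsager's rule shows that $\Phi_\kappa$ converges to $\Psi_\Delta$ after rescaling.
\end{enumerate}

\section{The deterministic estimates}\label{S3}

\subsection{Finite speed of propagation}

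\begin{lemma}\label{local}
Let $H$ be the sum of $H_A^{\e,0}$ and any real potential, restricted to any subset of $\Z^2$ containing $0$. Let $y=|\im z|>0$ and $\alpha\ne0$. Then
$$|e^{itH}(\alpha,0)|\le C|t|\min(1,e^{C|t|-c|\alpha|}),\qquad |(H-z)^{-1}(\alpha,0)|\le Cy^{-2}e^{-c\min(1,y)|\alpha|}.$$
A change of the potential outside $\Lambda_L$ changes $(H-z)^{-1}e_0$ by at most $Cy^{-2}e^{-c\min(1,y)L}$ in norm. If $F$ is smooth and $\|F^{(k)}\|_{L^1}\le C_k\e^{-k}$ for all $k\ge1$, then $|F(H)(\alpha,0)|\le C_k'\e^{-2}(\e|\alpha|)^{-k}$ for all $k$.
\end{lemma}

\begin{proof}
Expand $e^{itH}e_0$ in the Dyson series with respect to the hopping term. The $n$-th term has norm at most $(C|t|)^n/n!$, is supported in $\Lambda_{nr_0}$, and involves the potential only there. Together with unitarity this gives the first bound. It gives the same bound, with $L$ in place of $|\alpha|$, for the change of $e^{itH}e_0$. The resolvent bounds follow by a Laplace transform. The last bound follows from
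\begin{equation}\label{fourier}
F(x)=F(0)+\frac1{2\pi}\int\widehat{F'}(t)\,\frac{e^{itx}-1}{it}\,dt
\end{equation}
and $|\widehat{F'}(t)|\le C_k\e^{-1}\langle\e t\rangle^{-k}$, after splitting the integral at a small multiple of $|\alpha|$.
\end{proof}

\subsection{States in a narrow energy window}

Parametrize the Fermi curves by the Hamiltonian flow $\theta(t)$ of $\lambda$. By analyticity and Hypothesis \ref{H2}, for every unit vector $n$ some derivative of $n\cdot\theta(t)$ of positive order is non-zero at each point. By compactness, the order is bounded and the non-vanishing is uniform on a neighbourhood of $\lambda^{-1}(J)$. Van der Corput's lemma \cite[Ch.~VIII]{St} gives $\varrho\in(0,1]$ with
\begin{equation}\label{vdc}
\Big|\int_{\lambda=x}e^{i\theta\cdot\gamma}\,\frac{|d\theta|}{|\nabla\lambda|}\Big|\le C\langle\gamma\rangle^{-\varrho}
\end{equation}
for $x$ in a fixed neighbourhood of $J$. Inside this neighbourhood we may enlarge $J$ slightly, and we do so finitely many times without comment. For $E\in J$ set
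$$N_\delta(\psi)^2:=\|\psi\|^2+\delta^{-2}\|(H^\e-E)\psi\|^2 .$$

\begin{lemma}\label{smooth}
Let $\e\le\delta\le1$ and $R\ge\delta^{-1/2}$. If $Q$ is a translate of $\Lambda_R$, then $\|1_Q\psi\|^2\le CR\delta\,N_\delta(\psi)^2$.
\end{lemma}

\begin{proof}
By covariance we take $Q=\Lambda_R$. Put $W_j=i[H^\e,X_j]=\Op(\partial_j\lambda)$ and $B_j=1/\cosh(X_j/R)$. Taylor's formula and \eqref{prod} give
$$i\big[H^\e,\tanh(X_j/R)\,W_j\big]=R^{-1}W_jB_j^2W_j+\Oh(R^{-2}+\e).$$
The expectation of the left side in $\psi$ is $\Oh(\delta N_\delta^2)$. Hence $\|B_jW_j\psi\|^2\le CR\delta N_\delta^2$. The operator $B=B_1B_2$ commutes with $H^\e$ and $W_j$ up to $\Oh(1/R)$, so
$$\|W_1B\psi\|^2+\|W_2B\psi\|^2+\|(H^\e-E)B\psi\|^2\le CR\delta N_\delta^2 .$$
The symbol $p=|\nabla\lambda|^2+(\lambda-E)^2$ is larger than some $3c>0$. Approximating $\sqrt{p-2c}$ in the Wiener norm by a real trigonometric polynomial and using \eqref{prod}, we get $W_1^2+W_2^2+(H^\e-E)^2\ge c$ for small $\e$. Since $B$ is bounded below on $Q$, the lemma follows.
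\end{proof}

\begin{proposition}\label{lp}
Let $c_0:=\varrho/8$. For $\e\le\delta\le1$,
$$\|\psi\|_\infty^2\le C\delta\,N_\delta(\psi)^2,\qquad \|\psi\|_4^4\le C\delta^{1+c_0}N_\delta(\psi)^4 .$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first take $\e=0$ and use the Tomas--Stein argument. Let $K$ be the convolution operator with symbol $(1+\delta^{-2}(\lambda-E)^2)^{-1}$, so that $N_\delta(\psi)=\|K^{-1/2}\psi\|$. By the coarea formula and \eqref{vdc}, its kernel is bounded by $C\delta\langle\gamma\rangle^{-\varrho}+C\delta^2$. Thus $\|K^{1/2}\|_{2\to\infty}^2\le C\delta$.

The part of the kernel with $|\gamma|\le\delta^{-1/4}$ has $\ell^2$ norm $\Oh(\delta^{3/4})$ and $\ell^1$ norm $\Oh(1)$. The remaining part therefore has norm $\Oh(1)$ on $\ell^2$, and it has norm $\Oh(\delta^{1+2c_0})$ from $\ell^1$ to $\ell^\infty$. Young's inequality for the first part and interpolation for the second give
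$$\|K^{1/2}\|_{2\to4}^4=\|K\|^2_{4/3\to4}\le C\delta^{1+2c_0}.$$

\textbf{Step 2.} Let $\delta'=\delta^{1/2}$ and $R=1/\delta'$. Cover $\Z^2$ by translates $Q$ of $\Lambda_R$ with bounded overlap. Choose cut-offs $\chi_Q$ equal to $1$ on $Q$, with Lipschitz constant $\Oh(1/R)$, whose supports lie together with their $r_0$-neighbourhoods in concentric boxes $Q^*$ of side $\Oh(R)$.

After a magnetic translation which centres $Q$ at $0$, the Peierls phases in $Q^*$ are $1+\Oh(\e R)$, and $\e R\le\delta'$. So the quantity $N_{\delta'}(\chi_Q\psi)^2$, computed with $H^0$, is at most a constant times
$$n_Q:=\|1_{Q^*}\psi\|^2+\delta^{-1}\|1_{Q^*}(H^\e-E)\psi\|^2 .$$
We have $\sum_Qn_Q\le CN_\delta(\psi)^2$, and Lemma \ref{smooth} gives $n_Q\le C\delta'N_\delta(\psi)^2$. Step 1 at the scale $\delta'$ yields
$$\|\psi\|_\infty^2\le C\delta'\max_Q n_Q,\qquad \|\psi\|_4^4\le C(\delta')^{1+2c_0}\sum_Q n_Q^2,$$
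and both claims follow.
\end{proof}

The first bound implies $\nu_0([E-\delta,E+\delta])\le C\delta$ for $\delta\ge\e$. Hence, for $w\in\C_+$ with $\re w\in J$,
\begin{equation}\label{m0}
\im m_0(w)\le C(1+\e/\im w).
\end{equation}
From $|m_0(w)|^2\le\im m_0(w)/\im w$ and \eqref{scba} we get $g^2|\m_\kappa|\le g$. Therefore \eqref{m0} also holds for $\m_\kappa$. Finally, a dyadic decomposition in $|H^\e-E|$ shows that $Y:=(|H^\e-E|+\delta)^{-1/2}$ satisfies
\begin{equation}\label{Y}
\|Ye_\alpha\|^2\le C\ell,\qquad \|Y\|_{2\to4}\le C\delta^{(c_0-1)/4}.
\end{equation}

\section{Self-averaging and proof of Theorem \ref{main}\,(i)}\label{S4}

In this section we allow $0\le\kappa\le1/b$. Let $\delta=\e^{1-a}$ and $z=E+i\eta$, with $E\in J$ and $\e^{1+a}\le\eta\le\delta$.

We write $x\preceq y$ if $x\le C\e^{-ka}y$ for a numerical constant $k$ independent of $a$. This notation is used finitely many times, here and in Section \ref{S7}. We fix $a<c_0/20$ so small that $ka<c_0/20$ in each of these uses.

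\begin{proposition}\label{conc}
Let $F$ be a non-random operator with $\|F\|\le1$. Let $Z$ be either $G(0,0)$ or $\e\,(GFG^*)(0,0)$. Then $|\E Z|\preceq1$, and $|Z-\E Z|\le\e^{c_0/4}$ with overwhelming probability.
\end{proposition}

\begin{proof}
By Lemma \ref{local} we may replace $V$ by $V1_\Lambda$, where $\Lambda=\Lambda_{\e^{-3}}$, at the price of a deterministic error $\Oh(\e^\infty)$.

\textbf{Step 1.} The variables $v_\alpha$ are centred and sub-Gaussian. For Hermitian $n\times n$ matrices $A_\alpha$ one therefore has \cite[Cor.~3.7 and Thm.~4.1]{Tr}
$$\mathbb P\Big(\Big\|\sum v_\alpha A_\alpha\Big\|>\tfrac12\Big)\le2n\exp\Big(-c\,\Big\|\sum A_\alpha^2\Big\|^{-1}\Big).$$
We apply this to $A_\alpha=g|Ye_\alpha\rangle\langle Ye_\alpha|$, $\alpha\in\Lambda$, acting on the span of the $Ye_\alpha$. By \eqref{Y}, $\sum A_\alpha^2\le Cg^2\ell\,Y^2\le C\ell\e^a$. So the \emph{convex} set
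$$\Omega:=\{v\in\R^\Lambda:\ \|gYVY\|\le\tfrac12\}$$
has overwhelming probability.

\textbf{Step 2.} Let $v\in\Omega$, and let $u$ be $G\phi$ or $G^*\phi$. Pair the equation $(H^\e-E)u=\phi\pm i\eta u-gVu$ with $\operatorname{sgn}(H^\e-E)u$. Since $\eta\le\delta$, we obtain
\begin{equation}\label{energy}
\tfrac12\|Y^{-1}u\|^2\le\|Y^{-1}u\|\,\|Y\phi\|+2\delta\|u\|^2 .
\end{equation}
For $\phi=e_0$ we also have $\eta\|u\|^2=|\im u(0)|$ and $|u(0)|\le\|Ye_0\|\,\|Y^{-1}u\|$. Hence $\|Y^{-1}u\|\preceq1$, and \eqref{Y} gives
$$|G(0,0)|\preceq1,\qquad\|u\|\preceq\e^{-1/2},\qquad\|u\|_4\preceq\e^{(c_0-1)/4}.$$
Next take $\phi=FG^*e_0$. Then $\|Y\phi\|\preceq\e^{-1}$ and $\|G\phi\|\preceq\e^{-3/2}$, so \eqref{energy} gives $\e\|GFG^*e_0\|_4\preceq\e^{(c_0-1)/4}$. The same holds with $F^*$ in place of $F$.

\textbf{Step 3.} We have $\partial G/\partial v_\alpha=-gG|e_\alpha\rangle\langle e_\alpha|G$. By Step 2 and H\"older's inequality, on $\Omega$,
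$$|Z|\preceq1,\qquad \|\nabla_vZ\|\preceq g\,\e^{(c_0-1)/2}\preceq\e^{c_0/2}.$$
As $\Omega$ is convex, $Z|_\Omega$ extends to a function on $\R^\Lambda$ with Lipschitz constant $\preceq\e^{c_0/2}$. By Gaussian concentration in the variables $\xi_\alpha$, this extension lies within $\e^{c_0/4}/3$ of a constant with overwhelming probability. The same is then true of $Z$. Since always $|Z|\le\e^{-3}$, the proposition follows.
\end{proof}

\begin{lemma}\label{ibp}
There is a bounded function $\varpi_\alpha$ of $\xi_\alpha$ such that
$$\E[v_\alpha f(v_\alpha)]=\E[f'(v_\alpha)+\varpi_\alpha f''(v_\alpha)]$$
for every $f\in C^2(\R)$ which is bounded together with $f'$ and $f''$.
\end{lemma}

\begin{proof}
If $\E h(\xi)=0$ and $|h(x)|\le C\langle x\rangle$, then $\mathcal Sh(x):=e^{x^2/2}\int_x^\infty h(y)e^{-y^2/2}dy$ is bounded. Integration by parts gives $\E[h\psi]=\E[(\mathcal Sh)\psi']$ for Lipschitz $\psi$. The function $h_1=\mathfrak v'\,\mathcal S\mathfrak v$ is thus bounded and has mean $\E v^2=1$, and $\E[vf(v)]=\E[h_1f'(v)]$. Take $\varpi=\mathfrak v'\,\mathcal S(h_1-1)$.
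\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(i)}]
Put $m=\E G(0,0)$, $w=z+g^2m$ and $M=(H^\e-w)^{-1}$. Then $\im w\ge\eta$ and $|w-z|\preceq\e$, so \eqref{m0} gives $\|Me_0\|=\|M^*e_0\|\preceq\e^{-1/2}$. We start from
\begin{equation}\label{res}
G=M-M(gV+g^2m)G .
\end{equation}
For $u=Ge_0$, Lemma \ref{ibp} gives
$$\E[(gv_\alpha+g^2m)u(\alpha)]=g^2\,\E[d_\alpha u(\alpha)],\qquad d_\alpha:=m-G(\alpha,\alpha)+2g\varpi_\alpha G(\alpha,\alpha)^2 .$$
By Proposition \ref{conc} and covariance, $\E|d_\alpha|^2\preceq\e^{c_0/2}$. Also $\E\|u\|^2=\im m/\eta\preceq\e^{-1}$. By the Cauchy--Schwarz inequality, the vector $\E[(gV+g^2m)u]$ has norm $\preceq\e^{1/2+c_0/4}$. Hence \eqref{res} yields
\begin{equation}\label{mean}
|m-m_0(w)|\preceq\e^{c_0/4},\qquad\|\E Ge_0-Me_0\|\preceq\e^{c_0/4-1/2}.
\end{equation}
The second bound also holds for $G^*$ and $M^*$, by the same proof.

The point $z'=\Phi_\kappa(w)=z+g^2(m-m_0(w))$ satisfies $|z'-z|\preceq\e^{1+c_0/4}$, which is much smaller than $\eta$. By \eqref{uniq}, $m_0(w)=\m_\kappa(z')$. On the segment $[z,z']$ we have $|\m_\kappa'|\le2\im\m_\kappa/\eta\preceq\e^{-1}$. Thus $|m-\m_\kappa(z)|\preceq\e^{c_0/4}$.

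Proposition \ref{conc} now gives the claim for each fixed $z$, with a margin. Both sides are $\eta^{-2}$-Lipschitz in $z$, so a union bound over a net of mesh $\e^4$ gives it for all $z$ at once.
\end{proof}

\section{The density of states in the gaps}\label{S5}

Fix $w_0$ as in \eqref{gap}, and put $E_s:=\Phi_s(w_0)$ for $0\le s\le\kappa$.

\begin{proposition}\label{empty}
There is $c_2>0$ such that $\nu_s([E_s-c_2\e,E_s+c_2\e])\le\exp(-\e^{-c})$ for all $s\in[0,\kappa]$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the characteristics.} For $|w-w_0|\le b\e/2$, the bound on $\nu_0$ from Section \ref{S3} gives $|m_0|\le C\ell$ and $|m_0^{(k)}|\le C_k\e^{-k}$ for $k\ge1$. Since $m_0'(w_0)>0$, we have $b\le\Phi_s'(w_0)\le1$. Thus $|\Phi_s'-\Phi_s'(w_0)|\le b/2$ on a disc of radius $c\e$ around $w_0$.

Consequently $\Phi_s$ has a holomorphic inverse $w_s$ on a disc $|z-E_s|<8c_1\e$, with $c_1$ independent of $s$ and $\e$. This inverse preserves the sign of the imaginary part. By \eqref{uniq}, $m_0\circ w_s$ continues $\m_s$ to this disc. The continuation is real on the real axis and satisfies $|\m_s|\le C\ell$ and $|\m_s'|\le C/\e$. Differentiating $\Phi_s(w_s(x))=x$ gives $\partial_sw_s=\e\,\m_s\,w_s'$.

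Let $N=\lfloor\e^{-a/10}\rfloor$ and
$$U_k=\Big\{w\in\R:\ |w-w_0|\le c_1\e\Big(1-\frac k{2N}\Big)\Big\},\qquad p_k=\sup_{s\le\kappa}\nu_s(\Phi_s(U_k)),\qquad 0\le k\le N.$$
Fix $k\ge1$. Choose a smooth $0\le f\le1$, equal to $1$ on $U_k$ and supported in $U_{k-1}$, such that $F_s:=f\circ w_s$ satisfies $|F_s^{(j)}|\le C(N/\e)^j$ for $j\le3$. The function $F_s$ is supported in $|x-E_s|\le2c_1\e$, and $\partial_sF_s=\e\,\m_sF_s'$.

\textbf{Step 2: the evolution of $\nu_s$.} Let $H=H^{\e,s}$ and $g=\sqrt{s\e}$, and let $\mu$ be the random spectral measure of $H$ in $e_0$. By covariance,
$$\partial_g\E G(0,0)=-\sum_\alpha\E[G(0,\alpha)v_\alpha G(\alpha,0)]=-\E[v_0\,G^2(0,0)].$$
Lemma \ref{local} justifies the differentiation, with bounds polynomial in $1/|\im z|$. By the Helffer--Sj\"ostrand formula, $\partial_g\int Fd\nu_s=\E[v_0\int F'd\mu]$ for $F\in C_0^\infty(\R)$.

In the same way, the first two derivatives of $\int F'd\mu$ in $v_0$ are $g\,\mathcal I_2$ and $2g^2\mathcal I_3$, where
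$$\mathcal I_2=\iint F'[x,y]\,d\mu(x)d\mu(y),\qquad \mathcal I_3=\iiint F'[x,y,y']\,d\mu(x)d\mu(y)d\mu(y'),$$
and the brackets denote divided differences. With $F=F_s$, Lemma \ref{ibp} gives for $s>0$
\begin{equation}\label{flow}
\frac d{ds}\int F_s\,d\nu_s=\e\,\E\Big[\int\m_sF_s'\,d\mu+\tfrac12\mathcal I_2+g\varpi_0\mathcal I_3\Big].
\end{equation}

\textbf{Step 3: the cancellation.} We work on the overwhelming event of Theorem \ref{main}\,(i) for the parameter $s$. Let $\mu_{\rm in}$ be the restriction of $\mu$ to $|x-E_s|\le4c_1\e$, and let $h$ be the Stieltjes transform of $\mu-\mu_{\rm in}$. On that interval $\im G(x+i\e^{1+a})(0,0)\le C\e^a$, and so
\begin{equation}\label{in}
\mu_{\rm in}(\R)\le C\e^{1+a}.
\end{equation}
For $x\in\supp F_s$ we claim that
\begin{equation}\label{out}
0\le h'(x)\le C/\e,\qquad|h(x)-\m_s(x)|\le C\e^{a/2}.
\end{equation}
The first bound follows from $h'(x)\le C\e^{-1}\im G(x+i\e)(0,0)$. For the second, put $z=x+i\e^{1+a/2}$ and consider the list $h(x)$, $h(z)$, $G(z)(0,0)$, $\m_s(z)$, $\m_s(x)$. Consecutive terms differ by $\Oh(\e^{a/2})$. The reasons are, in order, the first bound, \eqref{in}, Theorem \ref{main}\,(i) and the bound on $\m_s'$.

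Decomposing $\mu$ in each variable, we find
\begin{align*}
\mathcal I_2&=\iint F_s'[x,y]\,d\mu_{\rm in}^{\otimes2}-2\int F_s'h\,d\mu,\\
\mathcal I_3&=\iiint F_s'[x,y,y']\,d\mu_{\rm in}^{\otimes3}-3\iint(F_s'h)[x,y]\,d\mu_{\rm in}^{\otimes2}+3\int F_s'h^2\,d\mu .
\end{align*}
Each divided difference vanishes unless one of its nodes lies in $\supp F_s$. By \eqref{in} and \eqref{out},
$$\e\Big|\int\m_sF_s'\,d\mu+\tfrac12\mathcal I_2\Big|\le CN^2\e^{a/2}\mu(\supp F_s),\qquad \e g|\mathcal I_3|\le CN^3g\,\ell^2\mu(\supp F_s).$$
Both prefactors tend to $0$ with $\e$.

\textbf{Step 4: the iteration.} Off the overwhelming event, the integrand in \eqref{flow} is bounded by a power of $1/\e$. We have $\int F_0\,d\nu_0=0$ and $\E\mu(\supp F_s)\le p_{k-1}$. Integrating \eqref{flow} gives
$$p_k\le\tfrac12p_{k-1}+C\exp(-\e^{-c}).$$
Hence $p_N\le2^{-N}+2C\exp(-\e^{-c})$. Finally, $\Phi_s(U_N)$ contains the interval of radius $bc_1\e/4$ around $E_s$.
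\end{proof}

\section{Localization and proof of Theorem \ref{main}\,(ii)}\label{S6}

Proposition \ref{empty} contains the first part of \eqref{dos}. We keep its notation.

\subsection{The fractional moments}

\begin{proposition}\label{FM}
The bound \eqref{loc} holds with $(\kappa,E)$ replaced by $(s,E_s)$, uniformly for all $s\le\kappa$ with $g=\sqrt{s\e}\ge\e^{100}$.
\end{proposition}

\begin{proof}
Write $H=H^{\e,s}$ and $\widetilde H=H_A^{\e,s}$. Let $\widetilde G$ be the resolvent of $\widetilde H$, and $\widetilde G_\Lambda$ that of its restriction $\widetilde H_\Lambda$ to a set $\Lambda$. We use the a priori bound of \cite{AM}: for every set $\Lambda$ and $0<p\le1/4$, the average of $|\widetilde G_\Lambda(\alpha,\beta)|^p$ over $v_\alpha,v_\beta$ alone is at most $C_pg^{-p}$. From now on $\Lambda=\Lambda_L$, with $L=\lceil\e^{-1-\vartheta/2}\rceil$.

\textbf{Step 1: the initial estimate.} Let $\Pi$ be the spectral projection of $H$ on $[E_s-c_2\e,E_s+c_2\e]$. By Proposition \ref{empty}, $\E\|\Pi1_\Lambda\|_{HS}^2\le|\Lambda|\exp(-\e^{-c})$. So with overwhelming probability $\|\Pi1_\Lambda\|\le1/2$, and then
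$$\|(H-E_s)\psi\|\ge\tfrac12c_2\e\|\psi\|\quad\text{for all $\psi$ supported in }\Lambda.$$
Take a partition $\sum\chi_j^2=1$ on a scale $R$. Near each $\supp\chi_j$, a gauge transformation reduces $A$ to size $\Oh(R\|\operatorname{curl}A\|_\infty)$. Applying the last bound to the gauged vectors $\chi_j\psi$ and summing the squares gives
$$\|(\widetilde H-E_s)\psi\|\ge\big(\tfrac12c_2\e-C/R-CR\|\operatorname{curl}A\|_\infty\big)\|\psi\|\ge\tfrac13c_2\e\|\psi\|.$$
Here $R$ is a large multiple of $1/\e$, and $\e^{-2}\|\operatorname{curl}A\|_\infty$ is small.

Let $0\le\chi\le1$ be a smooth cut-off on the scale $\e$, supported in $|x-E_s|\le c_2\e/4$ and equal to $1$ for $|x-E_s|\le c_2\e/5$. By Lemma \ref{local}, $\psi=\chi(\widetilde H_\Lambda)e_0$ is $\Oh(\e^\infty)$ within distance $r_0$ of the boundary of $\Lambda$. Thus $\|(\widetilde H-E_s)\psi\|\le\frac14c_2\e\|\psi\|+\Oh(\e^\infty)$. On our event this forces $\|\psi\|=\Oh(\e^\infty)$.

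For $|\re z-E_s|\le c_2\e/6$, put $F(x)=(1-\chi(x))/(x-z)$, so that
$$\widetilde G_\Lambda(0,\alpha)=F(\widetilde H_\Lambda)(0,\alpha)+\langle\psi,\widetilde G_\Lambda e_\alpha\rangle .$$
Lemma \ref{local} controls the first term. For the second we use the Cauchy--Schwarz inequality and $\E\|\widetilde G_\Lambda e_\alpha\|^{1/4}\le C|\Lambda|g^{-1/4}$. We obtain
\begin{equation}\label{init}
\E|\widetilde G_\Lambda(0,\alpha)|^{1/8}=\Oh(\e^\infty)\qquad\text{for }L-r_0\le|\alpha|\le L.
\end{equation}

\textbf{Step 2: decoupling.} The rest is the finite-volume criterion of \cite{ASFH}. We include the argument because the constants matter.

The bounded density and the Gaussian tails give $\E|v-\zeta|^p\le C\langle\zeta\rangle^p$ for $\zeta\in\C$ and $|p|\le1/2$. For $f=(v-\zeta_1)/(v-\zeta_2)$ it follows that $\E|f|^{\pm1/4}\le C(\langle\zeta_1\rangle/\langle\zeta_2\rangle)^{\pm1/4}$. By Jensen's inequality,
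$$(\E|f|^{1/4})^{1/2}\le C\,\E|f|^{1/8}.$$
The same holds if the numerator or the denominator is constant. Each entry of $\widetilde G$ is a fractional linear function of each single $v_\alpha$. By Minkowski's inequality, it satisfies the last bound also for the average over any two of the variables. With the a priori bound we get, for any set $O$ and any four sites,
\begin{equation}\label{dec}
\E\big[|\widetilde G_O(\alpha,\alpha')|^{1/8}|\widetilde G(\gamma,\beta)|^{1/8}\big]\le Cg^{-1/8}\,\E|\widetilde G(\gamma,\beta)|^{1/8}.
\end{equation}

\textbf{Step 3: the iteration.} Let $\Sigma=\Lambda_{L+r_0}\setminus\Lambda$ and $O=\Z^2\setminus\Lambda_{L+r_0}$. For $\beta\in O$ the resolvent identity gives
$$\widetilde G(0,\beta)=\big(\widetilde G_\Lambda\widetilde H\,1_\Sigma\widetilde G1_\Sigma\,\widetilde H\widetilde G_O\big)(0,\beta),\qquad
\widetilde G_O=1_O\widetilde G1_O+\widetilde G_O\widetilde H1_\Sigma\widetilde G1_O .$$
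The operators $\widetilde G_\Lambda$ and $\widetilde G_O$ are independent of each other and of the potential in $\Sigma$. In the first identity we use the a priori bound for the middle factor and \eqref{init} for the first factor. In the second identity we use \eqref{dec}. This gives
$$\E|\widetilde G(0,\beta)|^{1/8}\le L^3g^{-1/4}\,\Oh(\e^\infty)\max_{|\gamma|\le L+2r_0}\E|\widetilde G(\gamma,\beta)|^{1/8}.$$
The prefactor is less than $1/e$. The condition on $A$ is translation invariant, so the same inequality holds around every site. We iterate it $\lfloor|\alpha-\beta|/(L+2r_0)\rfloor$ times and finish with the a priori bound.
\end{proof}

\subsection{The Hall conductance}

Let $P,P'$ be two Fermi projections built from the same $V$, and put
$$\mathcal A=\sup_\alpha\langle\alpha\rangle^{20}\,\E\big(|P(0,\alpha)|+|P'(0,\alpha)|\big),\qquad d=\E\|(P-P')e_0\|.$$
The expectations of the two triple products in the definition of $\Ch$ differ by at most $3d$. They also differ by at most $\mathcal A\max(\langle\alpha\rangle,\langle\beta\rangle)^{-20}$. Taking the geometric mean and summing, we get
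\begin{equation}\label{cont}
|\Ch(P)-\Ch(P')|\le C(\mathcal Ad)^{1/2}.
\end{equation}

Choose couplings $0=g_0<\dots<g_n=\sqrt{\kappa\e}$ with increments between $\e^{100}$ and $2\e^{100}$. Put $s_j=g_j^2/\e$ and $H_j=H^{\e,s_j}$, and let $P_j$ be the Fermi projection of $H_j$ at $E_{s_j}$. For $j\ge1$ and $\alpha\neq0$ we have almost surely, as in \cite{AG},
$$P_j(0,\alpha)=-\frac1{2\pi}\int_\R(H_j-E_{s_j}-iy)^{-1}(0,\alpha)\,dy .$$
For $|y|\le1$ we use $|G(0,\alpha)|\le|y|^{-7/8}|G(0,\alpha)|^{1/8}$ and Proposition \ref{FM}. For $|y|>1$ we use Lemma \ref{local}. This gives $\E|P_j(0,\alpha)|\le C\e^{-13}e^{-\e^2|\alpha|}$. The projection $P_0$ is a smooth function of $H^\e$, to which Lemma \ref{local} applies. So every $\Ch(P_j)$ is an integer, and $\mathcal A\le C\e^{-53}$ for each pair $(P_j,P_{j+1})$.

Let $F$ decrease smoothly from $1$ to $0$ on the scale $\e$, within $c_2\e/2$ of $E_{s_j}$. Since $|E_{s_{j+1}}-E_{s_j}|\le C\e^{100}$, Proposition \ref{empty} gives $\E\|(P_i-F(H_i))e_0\|=\Oh(\e^\infty)$ for $i=j,j+1$. By Lemma \ref{local}, $\E\|Ve^{itH_j}e_0\|\le C\langle t\rangle$. Duhamel's formula and \eqref{fourier} then give
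$$\E\|(F(H_{j+1})-F(H_j))e_0\|\le C\e^{100}\int\langle\e t\rangle^{-3}\langle t\rangle\,dt\le C\e^{98}.$$
Thus $d\le C\e^{98}$, and \eqref{cont} shows that $\Ch(P_{j+1})=\Ch(P_j)$. This completes the proof of Theorem \ref{main}\,(ii).\qed

\section{Spreading inside the bands and proof of Theorem \ref{main}\,(iii)}\label{S7}

We use the notation of Section \ref{S4}, with $\eta=\e^{1+a}$. For $q\in\R^2$ put $F=e^{iq\cdot X}$ and $U=GFG^*$, and define
$$\mathcal T(q):=\E U(0,0)=\sum_\alpha e^{iq\cdot\alpha}\E|G(0,\alpha)|^2,\qquad \mathcal K(q):=\sum_\alpha e^{iq\cdot\alpha}|M(0,\alpha)|^2 .$$

\noindent\textbf{Step 1: an equation for $\mathcal T$.} Let $p=Ue_0$ and $u^*=G^*e_0$. Lemma \ref{ibp} gives
$$\E[(gv_\alpha+g^2m)p(\alpha)]=g^2\E[d_\alpha p(\alpha)]-g^2\E\big[\big(1-4g\varpi_\alpha\re G(\alpha,\alpha)\big)U(\alpha,\alpha)u^*(\alpha)\big].$$
By covariance, $\E U(\alpha,\alpha)=e^{iq\cdot\alpha}\mathcal T(q)$. We have $\E\|p\|^2\preceq\e^{-3}$ and $\E\|u^*\|^2\preceq\e^{-1}$. By Proposition \ref{conc} and the Cauchy--Schwarz inequality,
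$$\big\|\E[(gV+g^2m)p]+g^2\mathcal T(q)F\,\E u^*\big\|\preceq\e^{c_0/4-1/2}.$$
Apply \eqref{res} to $Fu^*$, take the expectation of the component at $0$, and replace $\E u^*$ by $M^*e_0$ using \eqref{mean}. Since $g^2|\mathcal T|\preceq1$, we obtain
\begin{equation}\label{T}
\big|\mathcal T(q)\big(1-g^2\mathcal K(q)\big)-\mathcal K(q)\big|\preceq\e^{c_0/4-1}.
\end{equation}

\noindent\textbf{Step 2: the mean free path.} By assumption $\im m\ge b/2$, so $\im w\ge c\e$. Then \eqref{m0} and \eqref{mean} give $\im w\le C\e$. Hence $\mathcal K(0)=\im m_0(w)/\im w$ lies between $c/\e$ and $C/\e$. Also $g^2\mathcal K(0)\le1$, because $g^2|m-m_0(w)|\le\eta$.

Let $\Pi$ be the spectral projection on $|H^\e-\re w|\le C_1\e$. The bound on $\nu_0$ gives $\|(1-\Pi)M^*e_0\|^2\le C/(C_1\e)$. Lemma \ref{smooth} gives $\|1_{\Lambda_R}\Pi M^*e_0\|^2\le CC_1R\e\,\mathcal K(0)$. Choose $C_1$ large, and then $R=c_3/\e$ with $c_3$ small. Then the sites $|\alpha|>R$ contribute at least half of $\mathcal K(0)$.

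\medskip\noindent\textbf{Step 3: conclusion.} Since $g^2\mathcal K(0)\le1$,
$$\re\big(1-g^2\mathcal K(q)\big)\ge g^2\sum_\alpha|M(0,\alpha)|^2(1-\cos q\cdot\alpha).$$
By Step 2, the average of the right side over the square $|q|\le\e^{1+2a/5}$ is at least $c\e^{4a/5}$. So \eqref{T} gives $|\mathcal T(q)|\le C\e^{-1-4a/5}$ for some $q$ in this square. On the other hand, $\mathcal T(0)=\im m/\eta\ge c\e^{-1-a}$. Hence
$$\sum_\alpha\E|G(0,\alpha)|^2(1-\cos q\cdot\alpha)\ge(1-o(1))\,\mathcal T(0).$$
For $|\alpha|\le\e^{-1-a/3}$ the factor $1-\cos q\cdot\alpha$ is $o(1)$, and elsewhere it is at most $2$. This proves \eqref{spread}.\qed

\section{The case of one closed Fermi curve}\label{S8}

We now assume Hypothesis \ref{H3} and define the Onsager levels by $S(\mathcal E_n)=2\pi\e(n+\frac12)$.

\subsection{The Onsager levels}

The next result is classical \cite{HS1,HS2}. We recall how it follows from the one-dimensional Bohr--Sommerfeld rule.

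\begin{proposition}\label{onsager}
Near $J$, the spectrum of $H^\e$ is contained in the union of the intervals $[\mathcal E_n-C\e^2,\mathcal E_n+C\e^2]$. Each of them has $\nu_0$-mass $\e/2\pi+\Oh(\e^\infty)$.
\end{proposition}

\begin{proof}
The operator $H^\e$ and the Weyl operator $\mathcal P=\lambda^w(\e D_x,x)$ on $L^2(\R)$ are the images of one element of the rotation algebra in two faithful representations. They have the same spectrum, and $\int fd\nu_0$ is the mean value of the Weyl symbol of $f(\mathcal P)$. The phase space translations $T_\gamma$, $\gamma\in2\pi\Z^2$, commute with $\mathcal P$.

Let $J'$ be a slightly larger interval. In $\R^2$, the set $\lambda^{-1}(J')$ is the disjoint union of the translates of one annulus. Choose a smooth real symbol which equals $\lambda$ near this annulus, avoids $J'$ outside it and is constant at infinity. Call its quantization $\mathcal P_0$. By the Bohr--Sommerfeld rule \cite{HR}, the spectrum of $\mathcal P_0$ near $J$ consists of simple eigenvalues $x_n=\mathcal E_n+\Oh(\e^2)$.

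The normalized eigenfunctions $\phi_n$ are microlocalized in the annulus. Therefore $(\mathcal P-x_n)\phi_n=\Oh(\e^\infty)$ in the Schwartz space, and the Gram matrix of the family $(T_\gamma\phi_n)$ is $1+\Oh(\e^\infty)$. Let $W$ send the canonical basis of an $\ell^2$ space to this family, and let $D$ be the multiplication by $x_n$. Then $\mathcal PW=WD+\Oh(\e^\infty)$.

Fix $\chi\in C_0^\infty$, equal to $1$ near $J$ and supported close to it. The symbol expansion of the functional calculus is local \cite[Ch.~8--9]{DS}, so
$$\chi(\mathcal P)=\sum_\gamma T_\gamma\chi(\mathcal P_0)T_\gamma^*+\Oh(\e^\infty)=W\chi(D)W^*+\Oh(\e^\infty).$$
Hence $W^*$ maps approximate eigenvectors of $\mathcal P$ with energy near $J$ to approximate eigenvectors of $D$, with norm bounded below. This locates the spectrum.

Finally, multiply the last identity by $f(\mathcal P)$, where $f$ is a smooth cut-off on the scale $\e$ around one $\mathcal E_n$, and take mean values of the symbols. The mean value is bounded by the operator norm. For $\sum_\gamma T_\gamma|\phi\rangle\langle\psi|T_\gamma^*$ it equals $(\e/2\pi)\langle\psi,\phi\rangle$. This gives the mass.
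\end{proof}

\begin{lemma}\label{limit}
For $E\in J$ and $\zeta\in\C$ put $\varphi=S(E)/\e-\pi+4\pi^2\rho\zeta$. Then
$$m_0(E+\e\zeta)=r-\pi\rho\cot(\varphi/2)+o(1),$$
uniformly when $\zeta$ is bounded and $\varphi$ stays away from $2\pi\Z$.
\end{lemma}

\begin{proof}
Fix a small $d>0$. By \eqref{prod}, the moments of $\nu_0$ converge to those of $\rho\,dx$. So the region $|x-E|>d$ contributes $r+\Oh(d)+o(1)$ to $m_0$.

In the region $|x-E|\le d$, Proposition \ref{onsager} allows us to replace $\nu_0$ by $\frac\e{2\pi}\sum\delta_{\mathcal E_n}$, with an error $o(1)$. Taylor's formula for $S$ gives
$$\frac\e{2\pi}\,\frac1{\mathcal E_n-E-\e\zeta}=\frac{2\pi\rho}{2\pi n-\varphi}+\Oh(\e).$$
There are $\Oh(d/\e)$ terms. The range of $2\pi n$ is symmetric about $\re\varphi$, up to a relative error $\Oh(d)+o(1)$. The sum is therefore $-\pi\rho\cot(\varphi/2)+\Oh(d)+o(1)$. Let $\e\to0$ and then $d\to0$.
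\end{proof}

\subsection{Proof of Corollaries \ref{C1} and \ref{C2}}

By compactness, it is enough to argue along sequences $\e\to0$ for which $E$, $\kappa$ and $\Theta(E)-2\pi n$ converge, where $n=n(\e)\in\Z$. Call the last limit $\Theta_*$. We describe the points $w=E+\e\zeta$ and $z=E+\e\zeta'$ by the coordinates
$$\varphi=S(E)/\e-\pi-2\pi n+4\pi^2\rho\zeta,\qquad \Theta'=\Theta(E)-2\pi n+4\pi^2\rho\zeta'.$$
The relation $z=\Phi_\kappa(w)$ becomes $\Theta'=\varphi+4\pi^2\kappa\rho\,(r-m_0(w))$. By Lemma \ref{limit}, in these coordinates $\Phi_\kappa$ converges to $\Psi_\Delta$, locally uniformly on $\C\setminus2\pi\Z$.

Suppose that $z\in\C_+$ and that its coordinate converges to a point $\Theta'$ with $\im\varphi_\Delta(\Theta')>0$. By Hurwitz's theorem, $\Phi_\kappa(w)=z$ has a solution $w\in\C_+$ whose coordinate tends to $\varphi_\Delta(\Theta')$. Then \eqref{uniq} gives
\begin{equation}\label{conv}
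\im\m_\kappa(z)\longrightarrow-\pi\rho\,\im\cot\big(\varphi_\Delta(\Theta')/2\big).
\end{equation}

\begin{proof}[Proof of Corollary \ref{C1}]
Apply \eqref{conv} and Theorem \ref{main}\,(i) with a fixed $\zeta'\in\C_+$. The Poisson integral of the rescaled density of states then converges at every point to that of $\rho D_\Delta(\Theta_*+4\pi^2\rho x)\,dx$. The functions $(1+x^2)\im(x-\zeta')^{-1}$ span a dense subspace of $C(\R\cup\{\infty\})$, so the first claim follows.

For \eqref{LK}, write $T=\e T_0$ and take $f(x)=\big(4T_0\cosh^2(x/2T_0)\big)^{-1}$. Its Fourier transform at the frequency $y$ is $\pi T_0y/\sinh(\pi T_0y)$, and we evaluate it at $y=4\pi^2\rho k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
The support of the law of $v_0$ is an interval with $0$ in its interior. For any $y$ in this interval there are, almost surely, arbitrarily large boxes on which $V$ is arbitrarily close to $y$. By Weyl's criterion and covariance, the spectrum contains a $cg$-neighbourhood of $\sigma(H^\e)$. Since $g\gg\e$, Proposition \ref{onsager} shows that it contains $J$.

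If $D_\Delta(\Theta_*)\ge b$, then \eqref{conv} applies to $z=E+i\e^{1+a}$, and the limit is $\pi\rho D_\Delta(\Theta_*)>0$. Part (ii) thus follows from Theorem \ref{main}\,(iii).

Now let $E\in I_n$, so that in the limit $\Delta<4$ and $\Theta_\Delta<\Theta_*<2\pi-\Theta_\Delta$. We have
$$\Psi_\Delta'(\varphi)=1-\frac{\Delta}{4\sin^2(\varphi/2)}.$$
Hence $\Psi_\Delta$ is an increasing diffeomorphism from $\{\varphi\in(0,2\pi):4\sin^2(\varphi/2)>\Delta\}$ onto $(\Theta_\Delta,2\pi-\Theta_\Delta)$. The derivatives of $\Phi_\kappa$ converge as well, by Cauchy's estimates. Therefore $E=\Phi_\kappa(w_0)$ for some $w_0\in(\mathcal E_n,\mathcal E_{n+1})$ which satisfies \eqref{gap} with a fixed positive constant in place of $b$. Theorem \ref{main}\,(ii) applies, and $c_n$ is the Hall conductance of the clean gap between $\mathcal E_n$ and $\mathcal E_{n+1}$.

By Proposition \ref{onsager}, the midpoints of two consecutive clean gaps stay in these gaps while the field $\e'$ varies in $[\e,\e+c\e^2]$. The mass between them is $\e'/2\pi+\Oh(\e^\infty)$. St\v reda's formula then gives $|c_{n+1}-c_n|=1$.

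Suppose that the supremum in \eqref{deloc} were finite. Then $E\mapsto\Ch(P^\kappa_E)$ would be integer valued on $[E',E'']$. It would also be continuous, by \eqref{cont} and the absence of atoms in $\nu_\kappa$. This contradicts $c_n\ne c_{n+1}$.
\end{proof}

\end{document}
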